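# The Wave Obstacle Problem in Two and Three Dimensions through Control Barrier Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A membrane vibrating above a rigid obstacle obeys the wave equation with a reaction force that is nonnegative and acts only at contact. For the string, solutions have been known for fifty years. In higher dimensions, a basic question has stayed open: *does an undamped solution exist?* Approximate solutions need not converge uniformly, so their reactions might survive in the limit at points away from the obstacle. We prove that this cannot happen in dimensions two and three, and obtain global weak solutions for finite-energy data, on any open set and with continuous coefficients. The proof uses high-order control barrier functions to build approximations that never cross the obstacle, and positivity of the wave kernel to show that the Lagrangian is weakly lower semicontinuous along supersolutions. Closed-form examples illustrate the construction and the role of the dimension.

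## I. Introduction

The obstacle problem for the wave equation is a basic model of an elastic body colliding with a rigid one. The displacement $u$ must stay above an obstacle $g$, and the obstacle pushes back with a force $\mu\ge0$ subject to the *contact condition* $\mu\,(u-g)=0$.

The one-dimensional theory goes back to Amerio and Prouse [2] and Schatzman [3]; see [6] for a review. For membranes, to the best of our knowledge, the following remains unsolved: *existence of a solution that satisfies the contact condition, without adding viscosity*. There are two difficulties: a) the force reaches the constraint only through its second time derivative, and b) in dimension $d\ge2$, bounded energy gives no uniform convergence, so $\mu\,(u-g)$ is a product of two weakly convergent factors. We resolve both for $d\le3$, the first with the barrier construction that Delimpaltadakis, Mestres, Cortés and Heemels [1] developed for feedback optimization.

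### Contributions

We replace the constraint on $u$ by a barrier constraint on $u+u_t/\beta$ and let $\beta\to\infty$. Our results are the following.

- In every dimension, the barrier dynamics are well posed, never cross the obstacle, dissipate energy, and satisfy the contact condition up to an error $O(1/\beta)$. Their equilibria are exactly the solutions of the static obstacle problem.
- For $d\le3$, the Lagrangian is weakly lower semicontinuous along supersolutions of the wave equation (Theorem V.2). Hence the contact condition survives weak limits (Theorem V.3).
- For $d\le3$, the obstacle problem has a global weak solution that satisfies the energy inequality and attains its initial data strongly (Theorem V.4). This is the main result.
- The semicontinuity theorem fails in high dimension (Proposition VI.1).

We do not settle existence for $d\ge4$, and we prove neither uniqueness nor energy conservation.

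### Related work

For the string, existence and finer properties are established in [2]–[6]. In higher dimensions, existence is known with viscosity [8], [9], under compactness hypotheses suited to beams and plates [10], and when the constraint acts only on the boundary [11], [12]. The monograph [13] covers the variational theory of contact.

The closest result is due to Bonafini, Novaga and Orlandi [7]. In any dimension, they construct functions with $u\ge g$, $\mu\ge0$ and an energy inequality. Their notion of solution does not include the contact condition, and Section VI-A shows that those properties alone allow a reaction in mid-air. We supply the missing condition.

High-order barrier functions are developed in [14]. The work [1] combines them with the safe gradient flow [15]. It lifts a state constraint through a chain of operators $\partial_t+\beta$, corrects only the rate of the input, and uses the collapse of the chain at steady state. We carry this design over to a partial differential equation. Related devices are constraint stabilization in mechanics [17] and hyperbolic inequalities with velocity constraints [18], whose monotone-operator treatment we borrow.

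Theorem V.2 is a one-sided compensated-compactness statement, and its localization follows the pattern of Tartar's theory [20]. The classical theorem needs the reactions to be compact in $H^{-1}$, while Murat's lemma [21] gives compactness only in $W^{-1,p}$ with $p<2$. We close this gap using positivity of the wave kernel for $d\le3$, a classical tool in blow-up theory [22].

## II. Problem statement

Let $\Omega\subseteq\mathbb R^d$ be open. Consider, for $t>0$ and $x\in\Omega$,

$$
Pu:=\rho\,u_{tt}-\operatorname{div}(A\nabla u)=\rho f+\mu,\qquad u\ge g,\quad \mu\ge0,\quad \mu\,(u-g)=0, \tag{1}
$$

with $u=0$ on $\partial\Omega$, $u(0)=u_0$ and $u_t(0)=u_1$.

**Assumption 1** *(Coefficients).* The function $\rho(x)$ and the symmetric matrix $A(x)$ are continuous on $\Omega$. For some $c_0>0$, we have $c_0\le\rho\le c_0^{-1}$ and $c_0I\le A\le c_0^{-1}I$.

Let $H=L^2(\Omega)$, with inner product $(v,w)=\int\rho vw$ and norm $|\cdot|_H$, and let $V=H_0^1(\Omega)\subset H\subset V'$. Define $L:V\to V'$ by $\langle Lv,w\rangle=a(v,w):=\int A\nabla v\cdot\nabla w$. We write $D=(\partial_t,\nabla)$, $s^\pm=\max\{\pm s,0\}$, and

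$$
q(v,w)=A\nabla v\cdot\nabla w-\rho\,v_tw_t,\qquad E(t)=\tfrac12|u_t(t)|_H^2+\tfrac12a(u(t),u(t)).
$$

Up to a constant factor, $q(u,u)$ is the Lagrangian density.

**Assumption 2** *(Data).* We have $g\in H^1_{\rm loc}(\Omega)$, $f\in L^2_{\rm loc}([0,\infty);H)$, $u_1\in H$, and $u_0\in K:=\{v\in V:v\ge g\}$. Moreover, $u_1\ge0$ a.e. on $\{u_0=g\}$.

The last condition excludes an impact at time zero. Both assumptions hold throughout, and $E_0$ denotes the energy of $(u_0,u_1)$.

Let $X=L^2_{\rm loc}([0,\infty);V)\cap H^1_{\rm loc}([0,\infty);H)$, and let $X_0$ consist of its elements that vanish for large $t$. The *reaction* of $u\in X$, for the data $(f,u_1)$, is the functional

$$
\langle\mu,\eta\rangle=\int_0^\infty\!\!\int_\Omega q(u,\eta)-\int_0^\infty(f,\eta)\,dt-(u_1,\eta(0)),\qquad\eta\in X_0. \tag{2}
$$

We write $\mu\ge0$ if $\langle\mu,\eta\rangle\ge0$ for every nonnegative $\eta\in X_0$.

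A *weak solution* of (1) is a function $u\in X$ with $u(0)=u_0$ and $u\ge g$ that satisfies the usual variational inequality (cf. [13]):

$$
\langle\mu,\eta\rangle\ge0\quad\text{for all }\eta\in X_0\text{ with }u+\eta\ge g. \tag{3}
$$

By a *cutoff* we mean a function $\phi\in C_c^\infty(\mathbb R\times\Omega)$ that is even in $t$ and takes values in $[0,1]$.

**Lemma II.1** *(Contact condition).* Let $u\in X$ and $u\ge g$. Then (3) holds if and only if $\mu\ge0$ and $\langle\mu,\phi^2(u-g)\rangle=0$ for every cutoff $\phi$.

Our goal is to construct a weak solution. All proofs are collected in Section VIII.

## III. Wave dynamics with a barrier constraint

Fix $\beta>0$ and define the barrier chain

$$
h_0=u-g,\qquad h_1=\partial_th_0+\beta h_0 .
$$

The inequality $h_1\ge0$ keeps $h_0$ nonnegative, and the force acts directly on $\partial_th_1$. We therefore leave the dynamics unchanged where $h_1>0$, and add the least force that maintains $h_1\ge0$.

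Put $z=u+u_t/\beta$, so that $h_1=\beta(z-g)$. For $z\in K$, let

$$
N_K(z)=\{\nu\in V':\langle\nu,v-z\rangle\le0\text{ for all }v\in K\}.
$$

The *barrier dynamics* are

$$
u_t=\beta(z-u),\qquad z\in K,\qquad u_{tt}+Lu+N_K(z)\ni f. \tag{BD}
$$

The first equation is a stable plant with input $z$ and steady state $u=z$. The inclusion determines the rate of that input. This is the architecture of [1], with one change: the last link of the chain is enforced by a normal cone instead of a quadratic program with finite gain (see [16] for their relation). The normal cone remains meaningful for the unbounded operator $L$.

To start with $h_1\ge0$, we use the initial data

$$
u(0)=u_0,\qquad u_t(0)=u_1^\beta:=\max\{u_1,-\beta(u_0-g)\}. \tag{4}
$$

We have $|u_1^\beta|\le|u_1|$. By Assumption 2 and dominated convergence, $u_1^\beta\to u_1$ in $H$ as $\beta\to\infty$.

**Remark 1** *(A resemblance to the chain).* A second-order barrier works because $(\partial_t+\beta)^2$ has an inverse with nonnegative kernel, namely $te^{-\beta t}$. For $d\le3$, the same holds for $(\partial_t+\beta)^2-\Delta$, even if the gain $\beta$ grows linearly with the spatial frequency. Applying this inverse to the reaction is what lets us pass to the limit.

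## IV. Well-posedness and safety results

The results of this section hold in every dimension.

### A. Well-posedness

A *strong solution* of (BD) is one for which $(u,z)$ is locally Lipschitz in time with values in $V\times H$. A *generalized solution* is a locally uniform limit in $V\times H$ of strong solutions whose forces converge to $f$ in $L^2_{\rm loc}([0,\infty);H)$.

**Proposition IV.1** *(Existence and uniqueness for (BD)).* For every $\beta>0$, problem (BD), (4) has a unique generalized solution $u_\beta\in C([0,\infty);V)\cap C^1([0,\infty);H)$.

### B. Safety

Let $E_\beta$ be the energy of $u_\beta$, and let $\mu_\beta$ be its reaction for the data $(f,u_1^\beta)$.

**Proposition IV.2** *(Safety).* For all $t\ge0$, we have $h_1(t)\ge0$ and $u_\beta(t)-g\ge e^{-\beta t}(u_0-g)\ge0$.

**Proposition IV.3** *(Dissipation and contact error).* We have $\mu_\beta\ge0$ and

$$
E_\beta(t)\le E_0+\int_0^t(f,\partial_tu_\beta)\,ds. \tag{5}
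$$

The family $u_\beta$ is bounded in $L^\infty(0,T;V)\cap W^{1,\infty}(0,T;H)$ for each $T$. For each cutoff $\phi$, there is $C_\phi$, independent of $\beta$, such that

$$
0\le\langle\mu_\beta,\phi^2(u_\beta-g)\rangle\le C_\phi/\beta. \tag{6}
$$

The reason for (6) is that $u_t=-\beta(u-g)$ wherever the force acts. The contact error is thus $1/\beta$ times the dissipated energy.

## V. Equilibria, weak limits and convergence to solutions

### A. Equilibria

At rest, $z=u$, so the barrier neither creates nor removes equilibria.

**Proposition V.1** *(Equilibria of (BD)).* Let $f$ be constant in time, $\bar u\in K$ and $\beta>0$. The solution of (BD) starting at $(u,u_t)=(\bar u,0)$ is constant if and only if $a(\bar u,v-\bar u)\ge(f,v-\bar u)$ for all $v\in K$.

### B. Weak limits of supersolutions

By (2), the only term of (6) that can misbehave in a weak limit is $\int\phi^2q(u_\beta,u_\beta)$. This form is indefinite, and the kinetic energy enters it with the unfavorable sign. The next result shows that a sign on the reaction compensates for this.

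**Theorem V.2** *(Lower semicontinuity of the Lagrangian).* Let $d\le3$ and $v_n\rightharpoonup v$ in $H^1_{\rm loc}(\mathbb R\times\Omega)$. Suppose that $Pv_n=\nu_n+k_n$, where each $\nu_n$ is a nonnegative distribution and $\{k_n\}$ is precompact in $H^{-1}_{\rm loc}(\mathbb R\times\Omega)$. Then, for every nonnegative $\phi\in C_c^\infty(\mathbb R\times\Omega)$,

$$
\liminf_{n\to\infty}\int\phi^2q(v_n,v_n)\ge\int\phi^2q(v,v).
$$

**Theorem V.3** *(Stability of the contact condition).* Let $d\le3$ and $u_n\rightharpoonup u$ in $X$, with $u\ge g$. Let $\mu_n$ be the reaction of $u_n$ for data $(f_n,u_{1,n})$ that converge to $(f,u_1)$ in $L^2_{\rm loc}([0,\infty);H)\times H$. Assume that:

1. $\mu_n\ge0$ for all $n$;
2. $\limsup_n\langle\mu_n,\phi^2(u_n-g)\rangle\le0$ for every cutoff $\phi$.

Then $u$ satisfies (3).

In particular, a weak limit in $X$ of weak solutions of (1) is a weak solution.

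### C. Existence

**Theorem V.4** *(Global weak solutions).* Let $d\le3$. Every sequence $\beta_n\to\infty$ has a subsequence along which $u_{\beta_n}$ converges weakly in $X$ to a weak solution $u$ of (1). Moreover:

1. $u\in L^\infty(0,T;V)\cap W^{1,\infty}(0,T;H)$ for every $T$;
2. $E(t)\le E_0+\int_0^t(f,u_t)\,ds$ for a.e. $t$;
3. $(u(t),u_t(t))\to(u_0,u_1)$ strongly in $V\times H$ as $t\downarrow0$ outside a null set.

No regularity of $\partial\Omega$ and no concavity of $g$ is required.

**Remark 2** *(Other approximations).* Conditions 1 and 2 of Theorem V.3 also hold for the classical penalty force $\mu_n=n\rho\,(g-u_n)^+$. The indispensable step is therefore Theorem V.2. Unlike penalization, (BD) respects the constraint at every finite gain.

## VI. Examples

In this section $\rho=1$, $A=I$ and $f=0$. All computations are in closed form.

### A. Why the contact condition is needed

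Let $\Omega$ be a ball, with first Dirichlet eigenfunction $e_1>0$ and eigenvalue $\omega^2$. Take a constant obstacle $g<-\sup e_1$, and set $t_1=\pi/(4\omega)$. Let $u=y(t)e_1$, where

$$
y(t)=-\sin\omega t\quad(t\le t_1),\qquad y(t)=-2^{-1/2}\cos\omega(t-t_1)\quad(t\ge t_1).
$$

Then $u>g$, the energy is nonincreasing, and $\mu=2^{-1/2}\omega\,\delta_{t_1}e_1\ge0$. The membrane is stopped by an obstacle that it never touches. Condition (3) rules this out.

### B. An oblique impact

Consider a plane front above $g=0$, ignoring boundary conditions. For $c>0$ and $\sigma\in\mathbb R^d$ with $|\sigma|<1$, put $u_\beta=U(t-\sigma\cdot x)$, where

$$
U(s)=-cs\quad(s\le-1/\beta),\qquad U(s)=\tfrac c\beta e^{-\beta s-1}\quad(s\ge-1/\beta).
$$

The reaction $(1-|\sigma|^2)U''$ is nonnegative and is supported where $h_1=U'+\beta U=0$. As $\beta\to\infty$, the solution tends to $c\,(\sigma\cdot x-t)^+$, which is a perfectly inelastic impact.

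### C. The role of the dimension

**Proposition VI.1** *(Failure of semicontinuity).* The conclusion of Theorem V.2 is false for $d=64$ and $P=\partial_t^2-\Delta$, even with $k_n=0$.

We have not optimized the number 64. The example limits the method, but it does not show nonexistence for (1).

## VII. Conclusions

We have proved that the undamped wave equation with an obstacle has global weak solutions in dimensions two and three. A barrier chain gave safe approximations with a contact error of order $1/\beta$. Positivity of the wave kernel then carried the contact condition to the limit. Open questions include existence for $d\ge4$, an impact law that selects a unique solution, and contact for the system of linear elasticity, to which our scalar positivity argument does not apply.

## VIII. Proofs and auxiliary technical results

**Proof of Lemma II.1.** Necessity follows by testing (3) with $\eta\ge0$ and with $\eta=\pm\phi^2(u-g)$.

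For sufficiency, let $\eta\in X_0$ satisfy $u+\eta\ge g$. Choose $\chi_k\in C_c^\infty([0,\infty)\times\Omega)$, supported in a common time interval, with $\chi_k\to\eta$ in $H^1((0,\infty)\times\Omega)$. Set

$$
\eta_k=\max\{-\eta^-,\min\{\chi_k,\eta^+\}\}.
$$

These functions vanish wherever $\chi_k$ does. They are bounded in $H^1$ and converge to $\eta$ in $L^2$, hence weakly in $H^1$. Also, $\eta_k\ge-\eta^-\ge g-u$.

Take a cutoff $\phi$ equal to one on the support of $\eta_k$. Then $\eta_k+\phi^2(u-g)\ge0$, so

$$
\langle\mu,\eta_k\rangle\ge-\langle\mu,\phi^2(u-g)\rangle=0.
$$

Letting $k\to\infty$ gives (3). ∎

**Proof of Proposition IV.1.** We use the following standard result [19, Ch. III]. Let $\mathcal M$ be maximal monotone on a Hilbert space, and let $\mathcal B$ be bounded and linear. If $U(0)\in D(\mathcal M)$ and $F$ is locally Lipschitz, then $U'+\mathcal MU+\mathcal BU\ni F$ has a unique locally Lipschitz solution. Any two such solutions satisfy

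$$
\|U(t)-\tilde U(t)\|\le e^{\|\mathcal B\|t}\Big(\|U(0)-\tilde U(0)\|+\int_0^t\|F-\tilde F\|\,ds\Big). \tag{7}
$$

Put $L_1=L+I$, and equip $V\times H$ with the inner product $\langle L_1u,\tilde u\rangle+\beta^2(z,\tilde z)$. For $z\in K$, define

$$
\mathcal M(u,z)=\big\{(-\beta z,\ \beta^{-1}(L_1u+\nu)):\ \nu\in N_K(z),\ L_1u+\nu\in H\big\}.
$$

Let $\mathcal B(u,z)=(\beta u,\ \beta(u-z)-u/\beta)$ and $F=(0,f/\beta)$. Since $u_{tt}=\beta z_t-\beta^2(z-u)$, the abstract inclusion is exactly (BD).

In the monotonicity product for $\mathcal M$, the terms containing $L_1$ cancel. What remains is $\beta\langle\nu-\tilde\nu,z-\tilde z\rangle\ge0$. The inclusion $(I+\mathcal M)(u,z)\ni(\bar u,\bar z)$ reduces to $u=\bar u+\beta z$ and

$$
z+L_1z+N_K(z)\ni\bar z-\beta^{-1}L_1\bar u.
$$

This is a coercive variational inequality on the nonempty closed convex set $K$, so it has a solution [23]. Hence $\mathcal M$ is maximal monotone.

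Taking $\nu=0$ shows that $D(\mathcal M)$ contains $\{u\in V:Lu\in H\}\times K$. The first factor is dense in $V$. The second is dense in

$$
K_H:=\{z\in H:z\ge g\}.
$$

Indeed, if $z\in K_H$ and $\chi_k\in C_c^\infty(\Omega)$ converge to $z-u_0$ in $H$, then $\max\{g,u_0+\chi_k\}\in K$ converges to $z$ in $H$.

By (4), $z(0)\in K_H$. Approximate the data and apply (7). This gives a unique generalized solution, continuous with values in $V\times K_H$. The identity $u_t=\beta(z-u)$ passes to the limit and gives $u_\beta\in C^1([0,\infty);H)$. ∎

**Proof of Proposition IV.2.** We have $z(t)\in K_H$, which means $h_1(t)\ge0$. Integrating $u_t=\beta(z-u)$ gives

$$
u_\beta(t)-g=e^{-\beta t}(u_0-g)+\int_0^te^{-\beta(t-s)}h_1(s)\,ds.\qquad∎
$$

**Proof of Proposition IV.3.** First consider a strong solution, and put $\mu(t)=u_{tt}+Lu-f\in-N_K(z(t))$. Since $z-u=u_t/\beta$, every $v\in K$ satisfies

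$$
\langle\mu(t),v-u\rangle\ge\beta^{-1}\langle\mu(t),u_t\rangle=\beta^{-1}\big(E'-(f,u_t)\big).
$$

Let $v\in X$ with $v\ge g$, and let $\psi\in C_c^1([0,\infty))$ be nonnegative. Multiply by $\psi$ and integrate by parts in time. In the notation (2), this yields

$$
\langle\mu,\psi(v-u)\rangle\ge-\frac{\mathcal D(\psi)}{\beta},\qquad
\mathcal D(\psi):=\psi(0)E(0)+\int_0^\infty\big(\psi'E+\psi\,(f,u_t)\big)dt. \tag{8}
$$

For fixed $v$ and $\psi$, both sides are continuous under the convergence that defines generalized solutions. Thus (8) holds for $u_\beta$.

By Proposition IV.2, we may take $v=u_\beta$. This gives $\mathcal D(\psi)\ge0$ for all $\psi\ge0$, so $E_\beta(t)-\int_0^t(f,\partial_tu_\beta)$ is nonincreasing. Since $E_\beta(0)\le E_0$, we obtain (5). Consequently,

$$
\sqrt{2E_\beta(t)}\le\sqrt{2E_0}+\int_0^t|f|_H\,ds,
$$

which proves the uniform bounds. In particular, $\mathcal D(\psi)$ is bounded independently of $\beta$.

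Now let $\eta\in X_0$ vanish for $t\ge T$ and satisfy $u_\beta+\eta\ge g$. Take $v=u_\beta+\eta$ in (8), with a fixed $\psi$ equal to one on $[0,T]$. Then

$$
\langle\mu_\beta,\eta\rangle\ge-C_T/\beta,
$$

where $C_T$ does not depend on $\eta$ or $\beta$. Applying this to arbitrarily large multiples of a nonnegative $\eta$ gives $\mu_\beta\ge0$. The choice $\eta=-\phi^2(u_\beta-g)$ gives (6). ∎

**Proof of Proposition V.1.** If the static inequality holds, then $f-L\bar u\in N_K(\bar u)$. So $u=z=\bar u$ is a strong solution, and it is the only solution. Conversely, a constant solution has $\mathcal D(\psi)=0$. Then (8), with $v\in K$ constant in time, gives the static inequality. ∎

**Proof of Theorem V.2.** We use Lemma VIII.2 below. The norm $\|\cdot\|_\lambda$ is defined there, and $\|\cdot\|$ is the $L^2(\mathbb R^{1+d})$ norm.

*Reduction to $v=0$.* By weak convergence,

$$
\int\phi^2q(v_n,v_n)=\int\phi^2q(v,v)+\int\phi^2q(v_n-v,v_n-v)+o(1).
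$$

We may therefore replace $v_n$ by $v_n-v$ and $k_n$ by $k_n-Pv$. By Rellich's theorem, $v_n\to0$ in $L^2_{\rm loc}$. Let $M=\sup_n\int\phi^2|Dv_n|^2$.

*Localization.* Fix $\delta\in(0,1)$. Choose finitely many nonnegative $\chi_j\in C_c^\infty(\mathbb R\times\Omega)$ with $\sum_j\chi_j^2=\phi^2$. By continuity of the coefficients, we can arrange that $\operatorname{diag}(-\rho,A)$ varies by at most $\delta$, in operator norm, on the support of each $\chi_j$. Set $w_{n,j}=\chi_jv_n$. Then $\|w_{n,j}\|\to0$, and

$$
\sum_j\int q(w_{n,j},w_{n,j})=\int\phi^2q(v_n,v_n)+o(1),\qquad
\sum_j\|Dw_{n,j}\|^2\le M+o(1). \tag{9}
$$

For a test function $\chi$, we have

$$
\int q(w_{n,j},\chi)=\int q(v_n,\chi_j\chi)+\int v_n\,q(\chi_j,\chi)-\int\chi\,q(v_n,\chi_j).
$$

As a functional of $\chi$, the second term tends to zero in $H^{-1}$. The third is given by a sequence that is bounded in $L^2$ and has fixed compact support, so it is precompact in $H^{-1}$. Hence

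$$
Pw_{n,j}=\chi_j\nu_n+k_{n,j},
$$

with $\{k_{n,j}\}_n$ precompact in $H^{-1}(\mathbb R^{1+d})$. For each fixed $k\in H^{-1}$, the norm $\|k\|_\lambda$ decreases to zero as $\lambda\to\infty$. Precompactness then gives

$$
\varepsilon_j(\lambda):=\sup_n\|k_{n,j}\|_\lambda\longrightarrow0\qquad(\lambda\to\infty).
$$

*Freezing the coefficients.* Let $P_j$ and $q_j$ have the coefficients frozen at a point of $\operatorname{supp}\chi_j$, and write $w=w_{n,j}$. The distribution $(P_j-P)w$ is the space-time divergence of a field with $L^2$ norm at most $\delta\|Dw\|$. Thus $e:=k_{n,j}+(P_j-P)w$ satisfies

$$
P_jw-e=\chi_j\nu_n\ge0,\qquad\|e\|_\lambda\le\delta\|Dw\|+\varepsilon_j(\lambda).
$$

Also, $|q(w,w)-q_j(w,w)|\le\delta|Dw|^2$. Lemma VIII.2, with $\theta=\sqrt\delta$, gives

$$
\int q(w,w)\ge-C\sqrt\delta\,\|Dw\|^2-C\lambda\|w\|\|Dw\|-C\delta^{-1/2}\varepsilon_j(\lambda)\big(\|Dw\|+\varepsilon_j(\lambda)\big),
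$$

where $C$ depends only on $c_0$.

Sum over $j$ and use (9). Let first $n\to\infty$ and then $\lambda\to\infty$. We obtain

$$
\liminf_n\int\phi^2q(v_n,v_n)\ge-CM\sqrt\delta.
$$

Since $\delta$ is arbitrary, the theorem follows. ∎

**Proof of Theorem V.3.** Passing to the limit in (2) gives $\mu\ge0$.

Extend $u_n$ evenly in time by $\tilde u_n(t)=u_n(|t|)$. For $\chi\in C_c^\infty(\mathbb R\times\Omega)$, put $\chi^e(t)=\chi(t)+\chi(-t)$. Then

$$
\langle P\tilde u_n,\chi\rangle=\langle\mu_n,\chi^e\rangle+\int_0^\infty(f_n,\chi^e)\,dt+2(u_{1,n},\chi(0)).
$$

The first term is a nonnegative distribution. The other two converge in $H^{-1}_{\rm loc}$, by the strong convergence of the data and the trace inequality. Theorem V.2 therefore applies to $\tilde u_n$. Since cutoffs are even in time,

$$
\liminf_n\int_{t>0}\phi^2q(u_n,u_n)\ge\int_{t>0}\phi^2q(u,u). \tag{10}
$$

Next, expand

$$
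\begin{aligned}
\langle\mu_n,\phi^2(u_n-g)\rangle={}&\int_{t>0}\phi^2q(u_n,u_n)-\int_{t>0}\phi^2q(u_n,g)+\int_{t>0}(u_n-g)\,q(u_n,\phi^2)\\
&-\int_0^\infty\big(f_n,\phi^2(u_n-g)\big)dt-\big(u_{1,n},\phi(0)^2(u_n(0)-g)\big).
\end{aligned}
$$

On the support of $\phi$, we have $u_n\to u$ and $Du_n\rightharpoonup Du$ in $L^2$. Also, $u_n(0)\rightharpoonup u(0)$ in $H$. So every term except the first converges to its counterpart for $u$. By (10) and condition 2,

$$
0\le\langle\mu,\phi^2(u-g)\rangle\le\liminf_n\langle\mu_n,\phi^2(u_n-g)\rangle\le0.
$$

Lemma II.1 now gives (3). ∎

**Proof of Theorem V.4.** *Convergence.* By Proposition IV.3 and a diagonal argument, a subsequence converges weakly in $X$ to a function $u$ that satisfies item 1. The conditions $u(0)=u_0$ and $u\ge g$ are preserved under weak limits. Since $u_1^\beta\to u_1$ in $H$, Proposition IV.3 verifies the hypotheses of Theorem V.3. Thus $u$ is a weak solution.

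*Energy.* Integrate (5) against a nonnegative compactly supported function of time. Weak lower semicontinuity of the energy then gives item 2.

*Initial data.* Let $S$ be the set of Lebesgue points of $u_t$ at which item 2 holds. It has full measure. For $v\in K$ and $s\in S$, test (3) with $\eta=\psi(t)(v-u)$, where $\psi$ equals one on $[0,s]$ and decreases linearly to zero on $[s,s+r]$. Letting $r\downarrow0$ gives

$$
(u_t(s),v-u(s))\ge(u_1,v-u_0)-o(1)\qquad(s\downarrow0).
$$

Take any sequence $s_k\downarrow0$ in $S$. Along a subsequence, $u_t(s_k)\rightharpoonup\bar u_1$ in $H$. Also, $u(s_k)\to u_0$ strongly in $H$ and weakly in $V$. Therefore

$$
(\bar u_1-u_1,v-u_0)\ge0
$$

for all $v\in K$, and by density for all $v\in K_H$.

It follows that $\bar u_1\ge u_1$, with equality a.e. on $\{u_0>g\}$. On the remaining set, $u_1\ge0$. Hence $|\bar u_1|\ge|u_1|$ a.e.

On the other hand, item 2 gives $\limsup_kE(s_k)\le E_0$. By weak lower semicontinuity, this forces $\bar u_1=u_1$, and both parts of the energy converge to their initial values. The convergence is therefore strong, which proves item 3. ∎

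**Proof of Proposition VI.1.** In this proof, norms are taken in $L^2(\mathbb R^{64})$. Let $\gamma$ be the multiple of $e^{-|x|^2/2}$ with $\|\gamma\|=1$. Put $\omega^2=38$ and

$$
F=(-\Delta-\omega^2)\gamma=(26-|x|^2)\gamma.
$$

Let $W_0\in\dot H^1(\mathbb R^{64})$ solve $-\Delta W_0=|F|$, and set $W=W_0+\gamma\cos\omega t$. Then

$$
PW=|F|+F\cos\omega t\ge0.
$$

Under the density $\gamma^2$, the variable $|x|^2$ has the Gamma distribution with shape 32 and scale 1. Hence $\|\nabla\gamma\|^2=32$ and $\big\||x|F\big\|^2=32(33+7^2)=2624$. Hardy's inequality $\|W_0/|x|\|\le\|\nabla W_0\|/31$ yields

$$
\|\nabla W_0\|^2\le2624/961<3.
$$

The time average of $\int q(W,W)\,dx$ is therefore

$$
\bar q=\|\nabla W_0\|^2+\tfrac12(32-38)<0.
$$

Define $v_n(t,x)=n^{31}W(nt,nx)$. These functions satisfy $Pv_n\ge0$ and have bounded energy. Their spatial $L^{64/31}$ norms are bounded and concentrate at $x=0$, so $v_n\rightharpoonup0$ in $H^1_{\rm loc}$. A change of variables and averaging in time give

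$$
\int\phi^2q(v_n,v_n)\longrightarrow\bar q\int\phi(t,0)^2\,dt.
$$

This is negative whenever $\phi(\cdot,0)\not\equiv0$. ∎

### A. Auxiliary results for the proof of Theorem V.2

Here $\rho$ and $A$ are constant and satisfy the bounds of Assumption 1. Let $\zeta=(\tau,\xi)$ be the space-time frequency. For $\lambda\ge1$ and $\theta\in(0,1]$, define

$$
\kappa=\sqrt{\xi\cdot A\xi/\rho},\qquad\Lambda=\lambda+\theta\kappa,\qquad p=\kappa^2-\tau^2,\qquad p_\Lambda=\kappa^2+(\Lambda+i\tau)^2 .
$$

Thus $p$ is the symbol of $P/\rho$, and $p_\Lambda$ is obtained by replacing $\partial_t$ with $\partial_t+\Lambda$. Put $b_\pm=\big||\tau|\pm\kappa\big|$.

**Lemma VIII.1** *(Damped wave operator).* Let $d\le3$. The Fourier multiplier $G$ with symbol $1/p_\Lambda$ is convolution with a finite nonnegative measure. Moreover,

$$
|p_\Lambda|\ge\tfrac\theta3(\lambda^2+b_+^2),\qquad\Big|p-\frac{p^2}{p_\Lambda}\Big|\le2\lambda b_++2\theta b_+^2. \tag{11}
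$$

*Proof.* We have

$$
\frac1{p_\Lambda}=\int_0^\infty e^{-i\tau t}\,e^{-\lambda t}\,e^{-\theta t\kappa}\,\frac{\sin t\kappa}{\kappa}\,dt.
$$

A linear change of the space variable makes $\kappa=|\xi|$. For $d=1,2,3$, the formulas of d'Alembert, Poisson and Kirchhoff show that $\sin(t|\xi|)/|\xi|$ is the multiplier of a nonnegative measure of mass $t$. The factor $e^{-\theta t|\xi|}$ is the multiplier of the Poisson kernel, which is a probability density. So $G$ is convolution with a nonnegative measure of mass $\lambda^{-2}$. This is the only point at which the dimension is used.

Factoring $p_\Lambda$ gives

$$
|p_\Lambda|^2=(\Lambda^2+b_-^2)(\Lambda^2+b_+^2).
$$

Since $\theta b_+\le b_-+2\Lambda$, we have $\theta^2(\lambda^2+b_+^2)\le6(\Lambda^2+b_-^2)$. The first bound follows.

For the second, note that $|p|=b_-b_+$ and

$$
|p_\Lambda-p|=|\Lambda^2+2i\Lambda\tau|\le2\Lambda(\Lambda^2+b_+^2)^{1/2}.
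$$

Therefore

$$
\Big|p-\frac{p^2}{p_\Lambda}\Big|=\frac{|p|\,|p_\Lambda-p|}{|p_\Lambda|}\le\frac{2\Lambda b_-b_+}{(\Lambda^2+b_-^2)^{1/2}}\le2\Lambda b_+.
$$

Finally, $\Lambda\le\lambda+\theta b_+$. ∎

**Lemma VIII.2** *(Lower bound for supersolutions).* Let $d\le3$. For $e\in H^{-1}(\mathbb R^{1+d})$, define

$$
\|e\|_\lambda^2=\int\frac{|\hat e(\zeta)|^2}{\lambda^2+|\zeta|^2}\,d\zeta,
$$

using the unitary Fourier transform. If $w\in H^1(\mathbb R^{1+d})$ and $e$ are real and $Pw-e\ge0$, then

$$
\int q(w,w)\ge-C\lambda\|w\|\|Dw\|-C\theta\|Dw\|^2-\frac C\theta\|e\|_\lambda\big(\|Dw\|+\|e\|_\lambda\big),
$$

where $C$ depends only on $c_0$.

*Proof.* After dividing by $\rho$, we may assume $\rho=1$. Note that $b_+$ is comparable to $|\zeta|$. By the first bound in (11), $G$ maps $H^{-1}$ into $H^1$, and

$$
|\langle e',Ge''\rangle|\le C\theta^{-1}\|e'\|_\lambda\|e''\|_\lambda\qquad\text{for all }e',e''\in H^{-1}. \tag{12}
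$$

Set $m=Pw$ and $\nu=m-e\ge0$. By Lemma VIII.1, $G\nu$ is a nonnegative $H^1$ function. It is therefore an $H^1$ limit of nonnegative test functions, and so $\langle\nu,G\nu\rangle\ge0$. Expanding this inequality gives

$$
\langle m,Gm\rangle\ge\langle e,Gm\rangle+\langle m,Ge\rangle-\langle e,Ge\rangle.
$$

Since $\|m\|_\lambda\le C\|Dw\|$, estimate (12) yields

$$
\langle m,Gm\rangle\ge-C\theta^{-1}\|e\|_\lambda\big(\|Dw\|+\|e\|_\lambda\big).
$$

By Plancherel's theorem and the second bound in (11),

$$
\Big|\int q(w,w)-\langle m,Gm\rangle\Big|\le\int\Big|p-\frac{p^2}{p_\Lambda}\Big|\,|\hat w|^2\,d\zeta\le C\lambda\|w\|\|Dw\|+C\theta\|Dw\|^2.
$$

Combining the last two inequalities proves the lemma. ∎
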